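\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Nram}{N_{\mathrm{ram}}}
\newcommand{\oN}{\overline N}

\title[Algebroid and parabolic curves on surfaces]{A height inequality for algebroid and parabolic curves on surfaces of log general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,D)$ be a surface of log general type and let $f:Y\to X$ be a holomorphic map, where $Y$ is a finite ramified covering of a punctured disc or an arbitrary parabolic Riemann surface. Outside the optimal exceptional set, we bound the order function of $f$ linearly by its truncated counting function and the ramification of $Y$. The constant does not depend on $Y$. This proves the Lang--Vojta conjecture for ramified coverings in dimension two, and extends the theorem of Guo, Hou and Xie on entire curves. Big Picard theorems for coverings with small ramification follow.
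\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Lang--Vojta conjecture for ramified coverings}

In Vojta's dictionary, entire curves correspond to rational points. Maps from ramified coverings of the plane, called algebroid curves, correspond to algebraic points, and the ramification plays the role of the discriminant. The following notion lets us treat these coverings together with general parabolic Riemann surfaces.

\begin{dfn}
A \emph{parabolic end} is a connected Riemann surface $Y$ with a proper surjective function $\rho:Y\to(\delta,\infty)$, where $\delta\ge0$, such that $\log\rho$ is harmonic. Its \emph{ramification divisor} is the zero divisor of the holomorphic form $\partial\log\rho$.
\end{dfn}

If $\pi:Y\to\{|z|>\delta\}$ is a finite ramified covering, we take $\rho=|\pi|$ and recover the ramification divisor of $\pi$. Any open parabolic Riemann surface, with one point removed, is a parabolic end, with $\log\rho$ an Evans--Selberg potential \cite{SN}. In all cases the counting function $\Nram(r)$ of the ramification divisor measures the growth of the Euler characteristic of $Y$.

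The notation from Nevanlinna theory is fixed in \S\ref{sec:nev}. The sign $\|$ indicates an estimate valid for all large $r$ outside a set of finite Lebesgue measure.

\begin{conj}\label{conj}
Let $X$ be a complex projective manifold and let $D$ be a simple normal crossing divisor such that $K_X+D$ is big. There are a proper Zariski closed set $Z\subset X$ and a constant $C$ such that
\[
T_f(r)\le C\bigl(\oN_f(r,D)+\Nram(r)\bigr)+O(\log r)\ \|
\]
for every parabolic end $Y$ and every holomorphic map $f:Y\to X$ with $f(Y)\not\subset Z$.
\end{conj}

For finite coverings, this is what Vojta's conjecture \cite[\S\S26--27]{Voj} predicts for pairs of log general type when the constant is left unspecified. It contains the logarithmic Green--Griffiths--Lang conjecture. Earlier work in this direction includes the following.

\begin{itemize}
\item For curves $X$, the inequality belongs to Ahlfors' theory of covering surfaces \cite{Ahl}.
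\item Algebroid curves in varieties with many one-forms were studied by Noguchi \cite{Nog}. Yamanoi \cite{Yam} treated projective varieties of maximal Albanese dimension. Cadorel, Deng and Yamanoi \cite{CDY} treated the quasi-projective case for coverings with small ramification.
\item P\u aun and Sibony \cite{PS} extended the method of jet differentials, and parts of McQuillan's work on surfaces with $c_1^2>c_2$ \cite{McQ}, to parabolic Riemann surfaces.
\item Guo, Hou and Xie \cite[Theorem 1.3]{GHX1} recently proved the inequality for entire curves on all surfaces of log general type. They also obtained the big Picard theorem for the punctured disc.
\end{itemize}

We prove Conjecture \ref{conj} for all surfaces and all parabolic ends.

\subsection{Main results}

Let $X$ be a smooth projective surface and let $D$ be a simple normal crossing divisor, possibly empty, with $K_X+D$ big. For an irreducible curve $\Gamma\not\subset D$, let $\widetilde\Gamma$ be its normalization and let $S_\Gamma\subset\widetilde\Gamma$ be the set of points over $D$. Denote by $\Sp(X,D)$ the union of $D$ and of all such curves with
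\[
2g(\widetilde\Gamma)-2+\#S_\Gamma\le0 .
\]
This is a finite union by \cite[Theorem 1.2]{GHX1}.

\begin{thmx}\label{thmA}
Let $H$ be an ample line bundle on $X$. There is a constant $C$, depending only on $(X,D,H)$, with the following property. For every parabolic end $Y$ and every holomorphic map $f:Y\to X$ with $f(Y)\not\subset\Sp(X,D)$,
\[
T_f(r,H)\le C\bigl(\oN_f(r,D)+\Nram(r)\bigr)+O(\log r)\ \|.
\]
\end{thmx}

In particular, for algebroid curves $C$ is independent of the number of sheets. There is no hypothesis on the Chern numbers or the irregularity. The exceptional set cannot be reduced, since each of its components outside $D$ carries a transcendental entire curve omitting $D$. Our constant is ineffective, and we do not obtain the sharp coefficients predicted by Vojta (see Remark \ref{rem:end}).

The first consequence is a big Picard theorem in which the finiteness of the topology of $Y$ is part of the conclusion.

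\begin{thmx}\label{thmB}
In the situation of Theorem \ref{thmA}, assume that
\[
\oN_f(r,D)+\Nram(r)=o(T_f(r,H))+O(\log r)\ \|.
\]
Then for large $r_1$ the set $\{\rho>r_1\}$ is a finite union of punctured discs, and $f$ extends holomorphically across their punctures.
\end{thmx}

The second consequence concerns varieties of any dimension. The case $m=0$ is \cite[Theorem A]{CDY}.

\begin{thmx}\label{thmC}
Let $V$ be a smooth quasi-projective variety of log general type. Let $G$ be a semi-abelian variety and let $S_1,\dots,S_m$ be smooth quasi-projective surfaces of log general type. Assume that there is a morphism $a:V\to G\times S_1\times\dots\times S_m$ with $\dim a(V)=\dim V$ whose components $V\to S_k$ are dominant.

Then there is a proper Zariski closed set $\Xi\subset V$ with the following property. Let $Y\to\{|z|>\delta\}$ be a finite ramified covering, with $\delta>0$, and let $f:Y\to V$ be holomorphic. If $f(Y)\not\subset\Xi$ and $\Nram(r)=o(T_f(r))+O(\log r)\ \|$, then $f$ has no essential singularity over $\infty$.
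\end{thmx}

The last assertion means that the covering extends over $\infty$ and that $f$ extends to a map into a projective compactification of $V$.

In \S\ref{sec:cons} we deduce Theorems \ref{thmB} and \ref{thmC} from Theorem \ref{thmA}. After fixing notation in \S\ref{sec:nev}, we show in \S\ref{sec:avg} that a linear isoperimetric inequality for discs passes to all bordered Riemann surfaces, with an error controlled by the Euler characteristic. This step works for targets of any dimension. In \S\ref{sec:disc} we derive the required inequality for discs from the work of Guo, Hou and Xie, which is the deep input. The proof of Theorem \ref{thmA} is completed in \S\ref{sec:proof}.

\section{Proofs of Theorems \ref{thmB} and \ref{thmC} from Theorem \ref{thmA}}\label{sec:cons}

\begin{proof}[Proof of Theorem \ref{thmB}]
Theorem \ref{thmA} and the hypothesis give $T_f(r,H)=O(\log r)\ \|$. Hence $\Nram(r)=O(\log r)\ \|$ as well. Both functions have the form $\int_{r_0}^r u(t)\,dt/t$ with $u$ non-negative and non-decreasing. Such an integral is at least $u(s)\log(r/s)$ for $s<r$, so $u$ is bounded in both cases.Thus $f$ has finite area on $\{\rho>r_0\}$, and $\rho$ has no critical point on $\{\rho\ge r_1\}$ for some $r_1$. Each of the finitely many components of $\{\rho>r_1\}$ is a cylinder. On one of them, let $\tau^*$ be a harmonic conjugate of $\tau=\log\rho$, and let $\kappa>0$ be its period. Then $\exp(-2\pi(\tau+i\tau^*)/\kappa)$ maps this component biholomorphically onto a punctured disc. Finally, a holomorphic map of finite area from a punctured disc to a projective manifold extends across the puncture (see e.g. \cite[Lemma 4.3]{CDY}).
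\end{proof}

For Theorem \ref{thmC} we use the following relative result.

\begin{thm}[{\cite[Theorem 11.7]{CDY}}]\label{thm:CDY}
Let $V$ be a smooth quasi-projective variety of log general type. Let $a:V\to G\times S$ be a morphism with $\dim a(V)=\dim V$, where $G$ is semi-abelian and $S$ is projective. There is a proper Zariski closed set $\Xi_0\subset V$ with the following property. Let $f:Y\to V$ be a holomorphic map from a finite ramified covering of $\{|z|>\delta\}$, and let $f_S:Y\to S$ be the induced map. If $f(Y)\not\subset\Xi_0$ and both $T_{f_S}(r)$ and $\Nram(r)$ are $o(T_f(r))+O(\log r)\ \|$, then $f$ has no essential singularity over $\infty$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmC}]
Write $S_k=X_k\setminus D_k$, with $X_k$ smooth and projective and $D_k$ a simple normal crossing divisor. Apply Theorem \ref{thm:CDY} with $S=\prod_k X_k$. Let $\Xi$ be the union of $\Xi_0$ and the preimages of the sets $\Sp(X_k,D_k)$. It is a proper subset of $V$ because the maps $V\to S_k$ are dominant.

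For $f$ as in the statement, the component $f_k:Y\to X_k$ omits $D_k$. By Theorem \ref{thmA},
\[
T_{f_k}(r)\le C\,\Nram(r)+O(\log r)=o(T_f(r))+O(\log r)\ \|.
\]
Hence Theorem \ref{thm:CDY} applies to $f$.
\end{proof}

\section{Nevanlinna theory on a parabolic end}\label{sec:nev}

Let $(Y,\rho)$ be a parabolic end. Fix a regular value $r_0$ of $\rho$ and put $Y(t)=\{r_0\le\rho\le t\}$. Let $f:Y\to M$ be a holomorphic map to a projective manifold. For a Hermitian line bundle $L$ on $M$ and an effective divisor $E$ not containing $f(Y)$, set
\[
T_f(r,L)=\int_{r_0}^r\frac{dt}{t}\int_{Y(t)}f^*c_1(L),
\qquad
N_f(r,E)=\int_{r_0}^r\deg\bigl(f^*E|_{Y(t)}\bigr)\frac{dt}{t}.
\]
The function $\oN_f(r,E)$ is defined in the same way, with each point of $f^{-1}(E)$ counted once. If $\nu(t)$ is the degree of the ramification divisor on $Y(t)$, we put $\Nram(r)=\int_{r_0}^r\nu(t)\,dt/t$.

We write $T_f(r)$ for the order function of a fixed ample line bundle. A change of $r_0$ or of the metric alters these functions by $O(\log r)$. For a finite covering it is customary to divide all of them by the degree. This does not affect our statements.

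Choose a metric on $\mathcal O(E)$ for which the canonical section satisfies $\|s_E\|\le1$. Let $m_f(r,E)\ge0$ be the integral of $-\log\|s_E\circ f\|$ over $\{\rho=r\}$ against $\frac1{2\pi}{*d}\log\rho$. Since $\log\rho$ is harmonic, the formulas of Poincar\'e--Lelong and Green show that $m_f(r,E)+N_f(r,E)-T_f(r,E)$ is an affine function of $\log r$. This gives Nevanlinna's inequality
\begin{equation}\label{eq:FMT}
0\le N_f(r,E)\le T_f(r,E)+O(\log r).
\end{equation}

Let $t>r_0$ be a regular value. By the maximum principle, every component of $Y(t)$ meets both boundary levels. So each component has Euler characteristic at most $0$, and their number is at most the number $b$ of components of $\{\rho=r_0\}$. At a zero of order $k$ of $\partial\log\rho$, the gradient of $\rho$ has index $-k$. Hence
\begin{equation}\label{eq:euler}
-\chi(Y(t))=\nu(t).
\end{equation}

Lengths and areas in $M$ are measured with a K\"ahler form $\omega$, the curvature form used to define $T_f(r)$. Let $A(t)$ be the area of $f$ on $Y(t)$, and let $\ell(t)$ be its length on $\{\rho=t\}$.

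\begin{lem}\label{lem:length}
For every $\varepsilon>0$ we have
$\int_{r_0}^r\ell(t)\,dt/t\le\varepsilon T_f(r)+O(\log r)\ \|$.
\end{lem}

\begin{proof}
The flux $\kappa=\int_{\rho=t}{*d}\log\rho$ is independent of $t$. The Cauchy--Schwarz inequality gives $\ell(t)^2\le\kappa\,tA'(t)$ at regular values. Therefore
\[
\ell(t)\le\frac\varepsilon2\bigl(1+A(t)\bigr)+\frac{\kappa}{2\varepsilon}\cdot\frac{tA'(t)}{1+A(t)}.
\]
After integration we get
\[
\int_{r_0}^r\ell(t)\frac{dt}t\le\frac\varepsilon2T_f(r)+\frac\kappa{2\varepsilon}\log\bigl(1+A(r)\bigr)+O(\log r).
\]
The function $T_f'/(1+T_f)^2$ is integrable, so $A(r)=rT_f'(r)\le r(1+T_f(r))^2\ \|$. The lemma follows.
\end{proof}

\section{From discs to bordered Riemann surfaces}\label{sec:avg}

Let $(M,\omega)$ be as in \S\ref{sec:nev}. Fix a smooth real $(1,1)$-form $\theta$, a proper Zariski closed set $Z\subset M$, and a bounded function $w:Z\to[0,\infty)$.

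Let $R$ be a compact Riemann surface with real analytic boundary and interior $R^\circ$. Let $f$ be a holomorphic map from a neighbourhood of $R$ to $M$ which sends no component into $Z$. Denote its area on $R$ by $A(f)$ and its length on $\partial R$ by $\ell(f)$. Put
\[
e(f)=\int_Rf^*\theta-\sum_{y\in R^\circ\cap f^{-1}(Z)}w(f(y)).
\]
We call $f$ a \emph{disc} when $R$ is the closed unit disc. Throughout this section we assume that, for some $c>0$,
\begin{equation}\label{eq:iso}
e(f)\le c\,\ell(f)\qquad\text{for every disc $f$ not contained in $Z$.}
\end{equation}

Inequality \eqref{eq:iso} then holds on every plane Jordan domain with piecewise analytic boundary. Indeed, if $h$ is its Riemann map, apply \eqref{eq:iso} to $z\mapsto f(h(sz))$ and let $s\to1$. The lengths converge because $h'$ belongs to the Hardy space $H^1$.

\begin{lem}\label{lem:avg}
If $R$ is connected and $\chi(R)\le0$, then
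\[
e(f)\le c\,\ell(f)+6c\sqrt{(1-\chi(R))\,A(f)}.
\]
\end{lem}

\begin{proof}
Removing a small disc from $R^\circ\setminus f^{-1}(Z)$ lowers $\chi$ by one, and changes $e(f)$, $\ell(f)$ and $A(f)$ as little as we wish. So it is enough to assume $\chi(R)<0$ and to prove the estimate with $-\chi(R)$ in place of $1-\chi(R)$.

Give $R$ the metric of curvature $-1$ induced from its double. The boundary is geodesic and the area is $-2\pi\chi(R)$. The universal cover $\widetilde R$ is a closed convex subset of the hyperbolic plane $\bH$, and $R=\Lambda\backslash\widetilde R$ for a torsion-free Fuchsian group $\Lambda$. Let $\tilde f$ be the lift of $f$.

For $p\in\bH$, let $\beta(p)$ be the closed ball of radius $1$ about $p$, and put $\Omega_p=\widetilde R\cap\beta(p)$. This set is convex. If its interior is non-empty, it is a closed Jordan domain with piecewise analytic boundary. Hence, for every $p$,
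\begin{equation}\label{eq:ball}
e(\tilde f|_{\Omega_p})\le
c\int_{\partial\widetilde R\cap\beta(p)}|\tilde f'|\,ds
+c\int_{\widetilde R\cap\partial\beta(p)}|\tilde f'|\,ds .
\end{equation}
Here $ds$ and $|\tilde f'|$ refer to the hyperbolic metric, and the left side is zero when $\Omega_p$ has empty interior.

We integrate \eqref{eq:ball} over $p\in\Lambda\backslash\bH$ with respect to the hyperbolic area $dp$. A unit ball has area $v=2\pi(\cosh1-1)$ and perimeter $v'=2\pi\sinh1$. Let $\lambda$ be a $\Lambda$-invariant signed measure on $\bH$ which is finite on the quotient, and let $u\ge0$ be a $\Lambda$-invariant function. By Fubini's theorem,
\[
\int_{\Lambda\backslash\bH}\lambda(\beta(p))\,dp=v\,\lambda(\Lambda\backslash\bH),
\qquad
\int_{\Lambda\backslash\bH}\int_{\partial\beta(p)}u\,ds\,dp=v'\int_{\Lambda\backslash\bH}u\,dp .
\]
Apply the first identity to the measure defining $e$ and to the measure $|\tilde f'|\,ds$ on $\partial\widetilde R$. Apply the second to $|\tilde f'|$, extended by zero outside $\widetilde R$. We obtain
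\[
e(f)\le c\,\ell(f)+c\,\frac{v'}{v}\int_R|f'|\,dp
\le c\,\ell(f)+c\,\frac{v'}{v}\sqrt{-2\pi\chi(R)\,A(f)} .
\]
The last step is the Cauchy--Schwarz inequality, together with $\int_R|f'|^2dp=A(f)$. Finally $\sqrt{2\pi}\,v'/v=\sqrt{2\pi}\coth\frac12<6$.
\end{proof}

The centres $p$ range over the whole of $\Lambda\backslash\bH$, not only over $R$. This gives all points of $R$ the same weight, so that the coefficients $w$ in $e(f)$ are preserved exactly. We shall need this in \S\ref{sec:proof}.

\begin{prop}\label{prop:transfer}
Let $Y$ be a parabolic end and let $f:Y\to M$ be holomorphic with $f(Y)\not\subset Z$. For every $\varepsilon>0$,
\[
\int_{r_0}^r e(f|_{Y(t)})\frac{dt}t
\le\varepsilon T_f(r)+\frac{18c^2}{\varepsilon}\Nram(r)+O(\log r)\ \|.
\]
\end{prop}

\begin{proof}
For a regular value $t$, apply Lemma \ref{lem:avg} to each component of $Y(t)$. Use $6c\sqrt{xy}\le\frac\varepsilon2x+\frac{18c^2}\varepsilon y$ and sum over the components. By \eqref{eq:euler},
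\[
e(f|_{Y(t)})\le c\bigl(\ell(t)+\ell(r_0)\bigr)+\frac\varepsilon2A(t)+\frac{18c^2}\varepsilon\bigl(\nu(t)+b\bigr).
\]
Integrate against $dt/t$ and apply Lemma \ref{lem:length} with $\varepsilon/2c$ in place of $\varepsilon$.
\end{proof}

\section{An inequality for discs on surfaces}\label{sec:disc}

For a disc $f$ not contained in a curve $E$, let $n(f,E)$ be the number of points of $f^{-1}(E)$ in the open unit disc. We use the theorem of Guo, Hou and Xie in the following form.

\begin{thm}[{\cite[\S21.3]{GHX1}; see also \cite[\S1.3]{GHX2}}]\label{thm:GHX}
Let $X$ be a smooth projective surface and let $D$ be a simple normal crossing divisor with $K_X+D$ big. There is a curve $B_0\supset D$ in $X$ with the following property. Let $f_j$ be discs, not contained in $D$, such that
\[
A(f_j)\to\infty,\qquad \ell(f_j)+n(f_j,D)=o(A(f_j)).
\]
Then for every compact set $K\subset X\setminus B_0$, the area of $f_j$ on $f_j^{-1}(K)$ is $o(A(f_j))$.
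\end{thm}

For $D=\emptyset$ this also follows from two published statements. By \cite[Theorem 1.1]{GHX1}, all entire curves lie in finitely many algebraic curves. By Duval's theorem \cite{Duv2}, any compact set charged by an Ahlfors current meets an entire curve.

It remains to treat discs which accumulate on a curve. The next lemma is a version of the boundary estimate \cite[(21.2)]{GHX1}, and goes back to the method of \cite{Duv1}. We prove it in the form that we need.

We use the islands theorem (\cite{Ahl}, \cite[Chapter VI]{Tsu}). Let $\sigma$ be the Fubini--Study form of mass one, and take $q\ge3$ discs in $\bP^1$ with disjoint closures. Then a non-constant holomorphic map $g$ from the closed unit disc to $\bP^1$ has at least
\[
(q-2)\int g^*\sigma-h\,\ell(g)
\]
simply connected islands over these discs. The constant $h$ depends only on the $q$ discs.

\begin{lem}\label{lem:islands}
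Let $M$ be a smooth projective surface and let $B=\sum B_i$ be a simple normal crossing divisor. Assume that there is a morphism $\varphi:M\to\bP^1$ which is non-constant on every $B_i$. Let $f_j$ be discs not contained in $B$, with $A_j=A(f_j)\to\infty$ and $\ell(f_j)=o(A_j)$. Assume that their area outside each neighbourhood of $B$ is $o(A_j)$. Then
\[
\int f_j^*c_1(K_M+B)\le n(f_j,B)+o(A_j).
\]
\end{lem}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. So we may assume that the currents of integration along $f_j$, divided by $A_j$, converge to a current $T$. It is closed, positive and supported on $B$. Hence $T=\sum a_i[B_i]$ with $a_i\ge0$ not all zero. Put $g_j=\varphi\circ f_j$ and $d_i=\deg\varphi|_{B_i}$. Then
\begin{equation}\label{eq:sheets}
\int g_j^*\sigma=A_j\sum_i a_id_i+o(A_j),\qquad \ell(g_j)=o(A_j).
\end{equation}

\textbf{Step 1.} \emph{Choice of neighbourhoods.}
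Let $\Sigma\subset\bP^1$ be a set of $q\ge3$ points which contains the critical values of all $\varphi|_{B_i}$ and the images of the double points of $B$. Take small round discs $U_s$ centred at the points $s\in\Sigma$, with disjoint closures. If they are small enough, then:
\begin{itemize}
\item each component of $B\cap\varphi^{-1}(\overline U_s)$ contains exactly one point $p$ over $s$;
\item this component is one disc, or two discs meeting at $p$, and $\varphi$ is unramified on them away from $p$;
\item in the second case it lies in a chart in which $B=\{xy=0\}$.
\end{itemize}
Choose a smaller concentric disc $U'_s$ whose boundary contains no critical value of any $g_j$. Let $\Gamma_p$ be the component of $B\cap\varphi^{-1}(\overline{U'_s})$ through $p$. Its boundary consists of one or two circles.

Fix disjoint small compact neighbourhoods $W_p$ of the sets $\Gamma_p$, contained in the above chart when $p$ is a double point. Also fix disjoint small tubular neighbourhoods of the boundary circles, which avoid $\varphi^{-1}(\Sigma)$. For a circle on one branch of a double point, we require its neighbourhood to avoid the other branch.

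By compactness there is $\eta>0$ with the following two properties. Every point over $\overline{U'_s}$ at distance at most $\eta$ from $B$ lies in some $W_p$. Every such point over $\partial U'_s$ lies in one of the tubular neighbourhoods.

\textbf{Step 2.} \emph{Islands which leave $B$.}
Let $I$ be a simply connected island of $g_j$ over $U_s$. Suppose that some $z\in I$ satisfies $g_j(z)\in\overline{U'_s}$ and $\operatorname{dist}(f_j(z),B)>\eta$. Take a ball about $f_j(z)$ of fixed radius less than $\eta/2$, small enough to be contained in $\varphi^{-1}(U_s)$. The map $f_j|_I$ is proper over this ball, so by Lelong's inequality its area in the ball is at least a fixed positive constant. The islands are disjoint, and the area at distance at least $\eta/2$ from $B$ is $o(A_j)$. Thus there are $o(A_j)$ islands of this kind.

\textbf{Step 3.} \emph{The other islands.}
In each remaining simply connected island $I$, choose a component $I'$ of $I\cap g_j^{-1}(U'_s)$. By the maximum principle it is a disc, and its boundary is smooth. The set $f_j(\overline{I'})$ lies in a single $W_p$. The loop $f_j(\partial I')$ lies in the tubular neighbourhood of a single boundary circle $\gamma$ of $\Gamma_p$, where it is homotopic to $m\gamma$ for some integer $m$. Let $k$ be the degree of $\varphi$ on $\gamma$. The proper map $g_j:I'\to U'_s$ has degree $mk$, so $m\ge1$.

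Suppose first that $p\in B_i$ is not a double point. Then $\int_{I'}g_j^*\sigma\ge k\,\sigma(U'_s)$. The measure $T\wedge\varphi^*\sigma$ gives mass $a_ik\,\sigma(U'_s)$ to the compact set $W_p\cap\varphi^{-1}(\overline{U'_s})$. Hence at most $a_iA_j+o(A_j)$ islands correspond to $p$.

Suppose next that $p$ is a double point, with $\gamma\subset\{y=0\}$, say. Then $x\circ f_j$ is holomorphic on $I'$ and winds $m\ge1$ times along $\partial I'$. So it has a zero in $I'$, and this zero belongs to $f_j^{-1}(B)$. Hence the double points together account for at most $n(f_j,B)$ islands.

\textbf{Step 4.} \emph{Conclusion.}
Let $s_i$ be the number of points of $B_i$ over $\Sigma$ which are not double points of $B$. The islands theorem, \eqref{eq:sheets} and Steps 2 and 3 give
\[
A_j\sum_i a_i\bigl((q-2)d_i-s_i\bigr)\le n(f_j,B)+o(A_j).
\]
By the Riemann--Hurwitz and adjunction formulas,
\[
(q-2)d_i-s_i=2g(B_i)-2+B_i\cdot(B-B_i)=(K_M+B)\cdot B_i .
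\]
Since $A_j^{-1}\int f_j^*c_1(K_M+B)$ tends to $\sum_i a_i(K_M+B)\cdot B_i$, the lemma is proved.
\end{proof}

We now choose a model on which both results apply. Take an embedded resolution of the curve $B_0$ of Theorem \ref{thm:GHX}. Then blow up the base points of a general pencil of very ample curves. We obtain a birational morphism $\mu:M\to X$ and a morphism $\varphi:M\to\bP^1$.

Let $B$ be the union of $\mu^{-1}(B_0)$ and the exceptional curves. It has simple normal crossings, and $\varphi$ is non-constant on each of its components. Let $D'\le B$ be the reduced preimage of $D$. The divisor $K_M+D'-\mu^*(K_X+D)$ is effective, so $K_M+D'$ is big.

\begin{prop}\label{prop:disc}
For every $\varepsilon>0$ there is $c>0$ such that every disc $f$ in $M$, not contained in $B$, satisfies
\[
\int f^*c_1(K_M+B)\le n(f,B)+\varepsilon A(f)+c\bigl(n(f,D')+\ell(f)\bigr).
\]
\end{prop}

\begin{proof}
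Suppose that $f_j$ violates the inequality with $c=j$, and put $A_j=A(f_j)$. The left side is $O(A_j)$, so $n(f_j,D')+\ell(f_j)=o(A_j)$.

After an automorphism of the disc we may assume that $f_j(0)\notin B$. Replacing $f_j(z)$ by $f_j(z^N)$ then multiplies every term of the inequality by $N$. So we may also assume that $A_j\to\infty$.

We claim that the area of $f_j$ over any compact set $K\subset M\setminus B$ is $o(A_j)$. Otherwise it is comparable to $A_j$ along a subsequence. Since $\mu$ is an isomorphism near $K$, the area of $\mu\circ f_j$ over $\mu(K)$ is then comparable to $A_j$, and so is the total area of $\mu\circ f_j$. But the boundary length of $\mu\circ f_j$ and its number of points over $D$ are $o(A_j)$. This contradicts Theorem \ref{thm:GHX}.

Lemma \ref{lem:islands} now applies, and contradicts the choice of $f_j$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:proof}

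We keep the notation $\mu:M\to X$, $B$ and $D'$. Let $L$ be the ample line bundle on $M$ with curvature form $\omega$. By Kodaira's lemma, there are a rational number $\varepsilon>0$ and an effective $\mathbb Q$-divisor $E$ such that
\begin{equation}\label{eq:kodaira}
K_M+D'\sim_{\mathbb Q}3\varepsilon L+E .
\end{equation}
Let $c$ be given by Proposition \ref{prop:disc} for this $\varepsilon$. Put $Z_0=\mu(B\cup\operatorname{Supp}E)$. None of these choices depends on $Y$ or on the map.

Let $f:Y\to X$ satisfy $f(Y)\not\subset\Sp(X,D)$. We may assume that $f$ is non-constant.

\medskip
\textbf{Case 1.} $f(Y)\not\subset Z_0$.

Let $F:Y\to M$ be the lift of $f$. Proposition \ref{prop:disc} is inequality \eqref{eq:iso} for
\[
\theta=c_1(K_M+B)-\varepsilon\omega,\qquad Z=B,\qquad w=1+c\,\mathbf 1_{D'} .
\]
Hence Proposition \ref{prop:transfer} gives
\begin{multline*}
T_F(r,K_M+B)\le\oN_F(r,B)+c\,\oN_f(r,D)+2\varepsilon T_F(r,L)\\
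+\frac{18c^2}{\varepsilon}\Nram(r)+O(\log r)\ \|.
\end{multline*}
By \eqref{eq:FMT},
\[
\oN_F(r,B)\le\oN_f(r,D)+T_F(r,B-D')+O(\log r).
\]
The coefficient of $\oN_F(r,B)$ above is exactly one, so the contribution of $B-D'$ cancels:
\[
T_F(r,K_M+D')\le(c+1)\oN_f(r,D)+2\varepsilon T_F(r,L)
+\frac{18c^2}{\varepsilon}\Nram(r)+O(\log r)\ \|.
\]
By \eqref{eq:kodaira} and \eqref{eq:FMT}, the left side is at least $3\varepsilon T_F(r,L)-O(\log r)$. Therefore
\[
T_F(r,L)\le\frac{c+1}{\varepsilon}\,\oN_f(r,D)+\frac{18c^2}{\varepsilon^2}\Nram(r)+O(\log r)\ \|.
\]
The form $\mu^*c_1(H)$ is bounded by a fixed multiple of $\omega$, so this proves the theorem in Case 1.

\medskip
\textbf{Case 2.} $f(Y)$ lies in one of the finitely many irreducible curves $\Gamma\subset Z_0$.

Since $\Gamma\not\subset\Sp(X,D)$, we have $2g(\widetilde\Gamma)-2+\#S_\Gamma>0$. Ahlfors' covering theorem \cite{Ahl} then gives a constant $c_\Gamma$ such that
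\[
A(g)\le c_\Gamma\bigl(n(g,S_\Gamma)+\ell(g)\bigr)
\]
for every non-constant disc $g$ in $\widetilde\Gamma$. This is \eqref{eq:iso} on $\widetilde\Gamma$, with $\theta$ the area form, $Z=S_\Gamma$ and $w=c_\Gamma$.

Apply Proposition \ref{prop:transfer}, with $\varepsilon=1/2$, to the lift $F:Y\to\widetilde\Gamma$ of $f$. We get
\[
T_F(r)\le2c_\Gamma\,\oN_f(r,D)+72c_\Gamma^2\,\Nram(r)+O(\log r)\ \|.
\]
The function $T_f(r,H)$ is at most a fixed multiple of $T_F(r)$. Taking for $C$ the largest of the finitely many constants obtained in the two cases, we complete the proof of Theorem \ref{thmA}. \qed

\begin{rem}\label{rem:end}
The estimates for discs in \S\ref{sec:disc}, and the cancellation in Case 1, follow \cite{GHX1}. What is added here is the passage to sources of arbitrary topology in \S\ref{sec:avg}.

In \cite{Nog,Yam,PS,CDY} the ramification enters through the lemma on logarithmic derivatives. This requires differential forms or jet differentials which do not vanish along the curve. In our argument it enters only through the Gauss--Bonnet formula.

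The price is a loss in the constants. Vojta's conjecture predicts
\[
T_f(r,K_X+D)\le\oN_f(r,D)+\Nram(r)+\varepsilon T_f(r)+O(\log r)\ \|
\]
for finite coverings. For entire curves on surfaces this is proved in \cite{GHX2}. For ramified coverings we have not proved it.
\end{rem}

\end{document}
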